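\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\Vh}{\widehat{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}

\begin{document}
\title[Almost all origamis have arithmetic KZ monodromy]{Almost all primitive origamis in non-hyperelliptic components have arithmetic Kontsevich--Zorich monodromy}
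\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, in every non-hyperelliptic component of every stratum of translation surfaces of genus $g\geq3$, the primitive origamis whose Kontsevich--Zorich monodromy has finite index in the integral symplectic group of rank $g-1$ have density one.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The affine group of an origami\footnote{A translation surface whose relative periods lie in $\Z^2$. It is tiled by unit squares.} $\cO$ preserves the subspace $H_1^{(0)}(\cO,\Q)$ of homology classes with zero holonomy. Its image $\Gamma(\cO)$ in $Sp(H_1^{(0)}(\cO,\Z))$ is the (non-tautological part of the) Kontsevich--Zorich monodromy of $\cO$. Following Sarnak \cite{Sa}, one would like to know how often this group is arithmetic rather than thin.

In genus two it is always arithmetic, by an argument of M\"oller \cite[Appendix B]{BKK}. Hubert and Matheus \cite{HM} found an origami in $\cH(1,1,1,1)$ for which $\Gamma(\cO)$ has finite index in $Sp(H_1^{(0)}(\cO,\Z))$, and they asked whether the majority of origamis of genus three have arithmetic monodromy. Infinite families were then found in $\cH(4)$ by Bonnafoux et al.\ \cite{BKK}, and in $\cH(6)$, $\cH(8)$ and $\cH(10)$ by Kany and Matheus \cite{KM}. Gong and Sanchez \cite{GS} gave a further example in genus four. Assuming a conjecture of Delecroix and Leli\`evre, the families of \cite{BKK} account for at least $1/8$ of the orbits in $\cH(4)$. As far as we know, finite index had not been established for any origami of genus $g\geq7$, nor unconditionally for a positive proportion of the origamis in any stratum of genus $g\geq3$.

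Call an origami \emph{primitive} if its absolute periods generate $\Z^2$. The main result of this note is the following.

\begin{theorem}\label{t.main}
Let $\cH$ be a non-hyperelliptic connected component of a stratum of genus $g\geq3$. Among the primitive origamis $\cO\in\cH$ with at most $n$ squares, the proportion of those for which $\Gamma(\cO)$ has finite index in $Sp(H_1^{(0)}(\cO,\Z))$ tends to $1$ as $n\to\infty$.
\end{theorem}

In particular, the question about the majority has a positive answer in every genus when origamis are counted by their number of squares.

\begin{corollary}\label{c.main}
Let $g\geq3$.
\begin{itemize}
\item[(i)] Among all origamis of genus $g$ with at most $n$ squares, the proportion for which $\Gamma(\cO)$ has finite index is at least $1/(\zeta(2g-1)\zeta(2g))-o(1)$. This constant exceeds $0.94$.
\item[(ii)] In the non-hyperelliptic components of $\cH(2g-2)$, such as $\cH^{odd}(4)$, Theorem \ref{t.main} holds without the word ``primitive''.
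\end{itemize}
\end{corollary}

\begin{remark}
It is also asked in \cite{HM} whether there are only finitely many exceptions in $\cH(4)$, and in \cite{KM} whether the exceptions in a stratum lie in finitely many proper orbit closures. We do not settle these questions, and we do not treat hyperelliptic components. See \S\ref{ss.final}.
\end{remark}

The note is organized as follows. In Section \ref{s.chains} we define \emph{good} origamis, which have two special two-cylinder directions, and we construct some in each component. In Section \ref{s.shear} we show that a positive proportion of origamis can be sheared to these examples. The idea of twisting cylinders of coprime circumferences independently comes from the work of Hubert--Leli\`evre \cite{HL} and McMullen \cite{Mc} in genus two. In Section \ref{s.density} we improve positive proportion to density one, adapting the non-correlation argument of Delecroix--Goujard--Zograf--Zorich \cite{DGZZ}. In Section \ref{s.arith} we deduce Theorem \ref{t.main} from theorems of Eskin--Filip--Wright \cite{EFW} and Singh--Venkataramana \cite{SV}. The latter was first applied to origamis in \cite{BKK}.

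\section{Origamis with two small cylinders}\label{s.chains}

\subsection{Good origamis}\label{ss.good}

Fix $\cH$ as in Theorem \ref{t.main}, with $\kappa$ zeros, and put $d=2g+\kappa-1$. Let $T=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$, $S=\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$ and $w=(1,0)$.

For $X\in\cH$ with set of zeros $\Sigma$, we identify $V=H^1(X,\Sigma;\Z)\simeq\Z^d$ with $H_1(X\setminus\Sigma;\Z)$ by duality. The periods of $X$ form a pair $(x,y)$ in $V\otimes\R$, and the area is the intersection number $\langle x,y\rangle$. Let $q$ be the quadratic form on $V/2V$ whose value on a simple closed curve is its winding number plus one \cite{Jo}. It satisfies $q(\alpha+\beta)=q(\alpha)+q(\beta)+\langle\alpha,\beta\rangle$, and it equals $1$ on core curves of cylinders. When all zeros are even, its Arf invariant is the spin parity of $X$.

Given a primitive vector $u\in\Z^2$, the lines of direction $u$ through the corners of the squares cut an origami into closed \emph{strips}. A strip whose core has holonomy $\ell u$ has area $\ell$. Modulo $2$, the numbers of vertical and horizontal strips are $q(x)$ and $q(y)$.

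We call $(x,y)$ \emph{alternating} if $q(x)=q(y)=\langle x,y\rangle$ modulo $2$. For an origami, this means that both defining permutations are even. The numbers $q(x),q(y),q(x+y)$ add up to $\langle x,y\rangle$, so either all three or exactly one of them equals $\langle x,y\rangle$. Thus $SL(2,\Z)$ preserves the alternating case, and it permutes the three other cases transitively. We refer to ``alternating or not'' as the \emph{class} of $(x,y)$.

\begin{definition}
Let $k_1,k_2\in\{1,2\}$. An origami is \emph{good of type $(k_1,k_2)$} if there is a basis $u_1,u_2$ of $\Z^2$ with the following properties. In the direction $u_i$, the origami consists of a cylinder $C_i$ of area $k_i$ with core holonomy $u_i$, together with exactly one more strip. Moreover, $C_1$ and $C_2$ have disjoint interiors.
\end{definition}

This notion is $SL(2,\Z)$-invariant, and good origamis are primitive. A good origami with $N$ squares has $k_i+1$ strips in the direction $u_i$. Hence
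\begin{equation}\label{e.class}
\text{it is alternating if and only if } k_1\equiv k_2\equiv N-1 \pmod 2.
\end{equation}

\subsection{Chains of slit tori}\label{ss.chains}

Slit a torus $\R^2/\Lambda$ along an embedded segment $[0,L]\times\{0\}$, where $L=\lambda_1+\lambda_2+\lambda_3$. From left to right, divide the upper side into intervals $I_1,I_2,I_3$ and the lower side into intervals $I_3',I_2',I_1'$, where $I_i$ and $I_i'$ have length $\lambda_i$. We use three types.
\begin{center}
\begin{tabular}{c|l|c}
type & $(\lambda_1,\lambda_2,\lambda_3)$ & entrance, exit\\ \hline
I & $(0,1,0)$ & $I_2,\ I_2'$\\
II & $(1,0,L-1)$, with $L\geq2$ & $I_1,\ I_1'$\\
III & $(\lambda_1,1,\lambda_3)$, with $\lambda_1,\lambda_3\geq1$ and $\gcd(\lambda_1+1,\lambda_3+1)=1$ & $I_2,\ I_2'$
\end{tabular}
\end{center}
In each case $\gcd(\lambda_1+\lambda_2,\lambda_2+\lambda_3)=1$. The interval exchange $I_i\mapsto I_i'$ is induced by the rotation by $\lambda_2+\lambda_3$ of a circle of length $L+\lambda_2$, so it permutes the $L$ unit segments of the slit cyclically.

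We obtain a \emph{block} of type I, II or III by gluing $I_i'$ to $I_i$ for every interval other than the entrance. There are two more kinds of blocks.
\begin{itemize}
\item A block of type II$^*$ is a torus of type II with $L=2$, in which $I_3'$ is glued to the entrance of a torus of type I, and the exit of that torus is glued to $I_3$.
\item An \emph{annulus} is a cylinder $\R/\Z\times[0,c]$, entered at the bottom and exited at the top.
\end{itemize}
A \emph{chain} is a cyclic sequence of blocks, including at least one annulus, in which each exit is glued to the next entrance. We call these unit segments the \emph{ports}.

\begin{lemma}\label{l.chains}
The component $\cH$ contains chains made of the following blocks, for all values of the lattices, of the heights and of the lengths $\lambda_i$:
\begin{itemize}
\item[(a)] annuli and $g-1$ blocks of types {\rm I} and {\rm II}, if $\cH$ is not an even spin component;
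\item[(b)] one annulus, one block of type {\rm III} and $g-3\geq1$ blocks of type {\rm I}, if $\cH=\cH^{even}(2g-2)$;
\item[(c)] annuli, one block of type {\rm II}$^*$ and $g-3\geq1$ blocks of type {\rm I}, if $\cH$ is an even spin component with $\kappa\geq2$.
\end{itemize}
\end{lemma}

\begin{proof}
The endpoints of a slit carry angle $2\pi$, its division points carry $\pi$, and the vertex on each boundary of an annulus carries $\pi$. All ports are closed loops in a chain. In a block of type I or III, the vertices are all identified, with total angle $4\pi$ or $8\pi$. In type II they form two classes of angle $3\pi$, one at the entrance and one at the exit. In type II$^*$ these angles are $5\pi$.

The zeros are therefore read off by going around the chain. An annulus ends the current zero and starts a new one. Type I adds $2$ to the order of the current zero, and type III adds $4$. Type II (resp.\ II$^*$) adds $1$ (resp.\ $2$) to the current zero, and then starts a new zero with order $1$ (resp.\ $2$). Pairing the odd zeros by blocks of type II, we reach the required stratum in each case.

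In a hyperelliptic component, the involution preserves each horizontal cylinder and exchanges its two boundaries. So if a saddle connection leads upwards from $C$ to $C'$, another leads upwards from $C'$ to $C$. This fails for our chains when each torus is a single horizontal cylinder, since there are at least three blocks. Hence the component is not hyperelliptic.

By \cite{KZ}, it remains to check the spin parity when all zeros are even. Insert a block of type I with rectangular lattice in a chain. Its horizontal and vertical cores span a symplectic plane with Arf invariant $1$. On the orthogonal complement, the old form $q$ is changed by $\langle\cdot,\omega\rangle$, where $\omega$ is the class of a port. Since $q(\omega)=1$, this also adds $1$ to the Arf invariant, so the parity is unchanged. Now delete all blocks of type I and merge adjacent annuli. In case (a) we are left with a torus, which is odd. In cases (b) and (c), rotating each torus and annulus by $\pi$ shows that we are left with a surface in $\cH^{hyp}(4)$ or $\cH^{hyp}(2,2)$. These components are even \cite{KZ}.
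\end{proof}

Fix such a sequence of blocks, and number its tori. We call tori $1$ and $2$ \emph{special}, and we choose them as follows.
\begin{itemize}
\item In case (a), they are any two tori, with torus $1$ of type I if that type occurs.
\item In case (b), torus $1$ has type I and torus $2$ has type III.
\item In case (c), they are the tori of types I and II, respectively, in the block II$^*$.
\end{itemize}
Their slits have lengths $L_1$ and $L_2$. The remaining $s\geq0$ tori are \emph{ordinary}. They have type I or II, and in the latter case we always take $L=3$. We write $\Lambda_j$ and $a_j$ for the lattice and the area of torus $j$, and $c$ for the total height of the annuli.

\subsection{Good chains}

Let $u_i=(x_i,b_i)\in\Z^2$, with $b_1,b_2>0$ and $\det(u_1,u_2)=1$. Put $v=u_1+u_2$ and $b=b_1+b_2$, and define
\begin{equation}\label{e.z}
z_1=u_1,\quad z_2=u_2,\quad
z_j=\begin{cases}v&\text{for $j$ ordinary of type I,}\\ v-2w&\text{for $j$ ordinary of type II,}\end{cases}
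\end{equation}
\[N_*=(L_1+s)b_1+(L_2+s)b_2+c.\]

\begin{proposition}\label{p.good}
Suppose that the annuli have integer heights, that $a_i=L_ib_i+k_i$ for $i=1,2$, that $a_j>3b$ for ordinary $j$, and that $\Lambda_j=\Z z_j+a_j\Z^2$ for all $j$. Suppose also that
\begin{equation}\label{e.gcd}
\begin{gathered}
\gcd(N_*,b_1)=L_2,\qquad \gcd(N_*,b_2)=L_1,\qquad \gcd(b,2b_2-1)=1,\\
\gcd\big(a_j-b,\,(2b_1+1)(2b_2-1)\big)=1\quad\text{for ordinary }j.
\end{gathered}
\end{equation}
Then the chain is good of type $(k_1,k_2)$.
\end{proposition}

For later use, note that its number of squares is
\begin{equation}\label{e.N}
N=N_*+k_1+k_2+\sum_{j\text{ ordinary}}(a_j-b).
\end{equation}

\begin{proof}
The vectors $z_j$ are primitive. For $v-2w$ this follows from \eqref{e.gcd} and the congruence $(x_1+x_2)b_2\equiv1\pmod b$.

For a primitive vector $z$, the lattice $\Z z+a\Z^2$ is the only sublattice of index $a$ containing $z$. The corresponding torus is a cylinder with core $z$ and transverse coordinate $\det(\cdot,z)\in\R/a\Z$. It is a single strip in a primitive direction $u$ if and only if $\gcd(\det(u,z),a)=1$. By our assumptions on the areas, the parallelogram spanned by the slit and $z_j$ embeds in torus $j$. For $i=1,2$, its complement in torus $i$ is a cylinder $C_i$ with core $u_i$ and area $k_i$. The cylinders $C_1$ and $C_2$ have disjoint interiors.

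Write $\{i,i'\}=\{1,2\}$ and $\varepsilon=\det(u_i,u_{i'})=\det(u_i,v)=\pm1$. We flow in the direction $u_i$. The strips cut each horizontal unit segment into $b_i$ \emph{lanes}, numbered from left to right by $\Z/b_i\Z$. Crossing a parallelogram with horizontal base and side $z$ shifts a lane by $\det(u_i,z)$. We first describe how each piece acts on lanes.

\emph{Annuli.} Together they act as the rotation by $cx_i$.

\emph{Torus $i$.} The first return to the slit is the identity. The unit segments are permuted cyclically, so this torus does not shift the lanes. Every trajectory outside $C_i$ meets the slit.

\emph{Torus $i'$ and the ordinary tori of type {\rm I}.} All lanes of the slit but one cross the parallelogram and are shifted by $\varepsilon$. The first return map is a bijection, so it is the rotation by $\varepsilon$ of all $Lb_i$ lanes. The torus is a single strip, so every trajectory meets the slit.

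\emph{Ordinary tori of type {\rm II}.} Since $v=z_j+2w$, the parallelogram $P$ spanned by the entrance and $v$ ends on the exit. It lies in the parallelogram spanned by the slit and $z_j$. As before, the block acts on the lanes of the port as the rotation by $\varepsilon$. Now delete $P$ and glue its two sides parallel to $v$. The two triangles left in the larger parallelogram form a cylinder with core $z_j$, so we obtain a torus of area $a_j-b$ whose lattice contains $z_j$. As $\det(u_i,z_j)=2b_i+\varepsilon$, this torus is a single strip by \eqref{e.gcd}. That strip crosses the seam. Hence every trajectory in the block enters $P$, and then reaches the exit.

It follows that every strip outside $C_i$ meets the slit of torus $i'$. We must show that the first return map $F$ to this slit is a single cycle. Put $L=L_{i'}$, and label the lanes by pairs $(m,r)$, where $m$ is a unit segment and $r\in\Z/b_i\Z$. The rotation by $\varepsilon$ of all $Lb_i$ lanes is the map $(m,r)\mapsto(m,r+\varepsilon)$ followed by an $L$-cycle $\tau$. The cycle $\tau$ is supported on the $L$ lanes with one fixed value of $r$. So $F$ is conjugate to $\tau F_0$, where
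\[F_0(m,r)=\big(\pi(m),\ r+\varepsilon+\rho\,\mathbf{1}_{m=\text{exit}}\big),\qquad \rho=\varepsilon s+cx_i,\]
and $\pi$ is a cyclic permutation of the unit segments. This description also holds in case (c).

The map $F_0^L$ rotates $r$ by $\varepsilon L+\rho$. Since $\varepsilon x_ib_{i'}\equiv1\pmod{b_i}$, we have
\[\varepsilon b_{i'}(\varepsilon L+\rho)\equiv(L+s)b_{i'}+c\equiv N_*\pmod{b_i}.\]
By \eqref{e.gcd}, $\gcd(\varepsilon L+\rho,b_i)=L$. Thus $F_0$ has exactly $L$ cycles, and $L$ divides both $\rho$ and $b_i$. If $\iota(m)\in\Z/L\Z$ is the position of $m$ in the cycle $\pi$, then $r-\varepsilon\iota(m)$ modulo $L$ is invariant under $F_0$. The $L$ lanes moved by $\tau$ therefore lie in distinct cycles of $F_0$, and $\tau F_0$ is a single cycle.
\end{proof}

\section{Shearing origamis to good chains}\label{s.shear}

\subsection{Families with fixed real periods}\label{ss.families}

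For each torus, we consider lattices of one of the two forms
\begin{align}
\Lambda_j&=\Z(-\lambda_2-\lambda_3,\,y_j)+\Z(\lambda_1+\lambda_2,\,y_j'),&&0<y_j'<y_j,\label{e.V1}\\
\Lambda_j&=\Z(0,y_j)+\Z(e_j,y_j'),&&0<y_j.\label{e.V2}
\end{align}
The second form is allowed only for type I, and $e_j\geq2$ is a fixed integer. In both cases the slit is embedded.

For \eqref{e.V1}, the upward flow carries $I_1,I_2,I_3$ onto $I_1',I_2',I_3'$ in times $y_j$, $y_j+y_j'$, $y_j'$, and the resulting rectangles fill the torus. For \eqref{e.V2}, it carries $I_2$ onto $I_2'$ in time $y_j$. The rest of that torus is a \emph{spare} vertical cylinder of circumference $y_j$, whose twist is $y_j'$.

So the chain is vertically periodic. One vertical cylinder crosses all the ports. One crosses each remaining interval $I_i$, and in the block II$^*$ it also passes through the inner torus. The others are the spare cylinders. Let $\ell_r$ be the circumferences of these cylinders and $h_r$ their widths, which are fixed integers.

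Let $\varphi$ denote the list of all $y_j$, $y_j'$ and heights of annuli. The $\ell_r$ are linearly independent linear forms in $\varphi$. Let $Z(\varphi,t)$ be obtained from the chain by twisting each non-spare vertical cylinder by an amount $t_r$. Its area $\sum a_j+c$ does not depend on $t$.

In each case of Lemma \ref{l.chains}, there are exactly $d$ parameters $(\varphi,t)$. The real part $x$ of the periods of $Z(\varphi,t)$ is a fixed integral class. The imaginary part $y$ depends linearly on $(\varphi,t)$. The parameter $t_r$ is the period of $y$ on the interval crossed by cylinder $r$, and once the twists are undone the entries of $\varphi$ are periods as well. So $(\varphi,t)\mapsto y$ identifies $\Z^d$ with $V$, and we also write $Z(y)$.

Let $\cC\subset\R^d$ be the nonempty open cone defined by the inequalities in \eqref{e.V1} and \eqref{e.V2}, the positivity of the heights, and $a_j>3(a_1+a_2)$ for ordinary $j$. It is invariant under twisting any vertical cylinder. In other words, it is given by linear inequalities on the lengths of the vertical saddle connections.

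A \emph{family} consists of these discrete choices (the slit lengths, the forms of the lattices and the $e_j$) together with a type $(k_1,k_2)$.

\subsection{Local conditions}

Given a family, define $b_i=(a_i-k_i)/L_i$, and then $b$ and $N_*$, as affine functions of $\varphi$. For a prime $p$, we call $(\varphi,t)\in\Z_p^d$ \emph{$p$-admissible} if the following conditions hold.
\begin{itemize}
\item[(P1)] There is $m\in\Z_p$ with $mh_r+t_r\in\ell_r\Z_p$ for all $r$, where $t_r=0$ for spare cylinders.
\item[(P2)] There are $u_i=(x_i,b_i)\in\Z_p^2$ with $\det(u_1,u_2)=1$ such that $\Lambda_j\otimes\Z_p=\Z_pz_j+a_j\Z_p^2$ for all $j$, with $z_j$ as in \eqref{e.z}.
\item[(P3)] The conditions \eqref{e.gcd} hold in $\Z_p$.
\end{itemize}

\begin{lemma}\label{l.localglobal}
If $(\varphi,t)\in\cC\cap\Z^d$ is $p$-admissible for all $p$, and $a_1,a_2>2$, then $Z(\varphi,t)$ is good of type $(k_1,k_2)$.
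\end{lemma}

\begin{proof}
The shear $S^m$ twists cylinder $r$ by $mh_r$. By (P1) and the Chinese remainder theorem, some $S^m$ takes $Z(\varphi,t)$ to the chain $Z(\varphi,0)$.

By (P2), the $b_i$ are coprime positive integers. Choose $u_1,u_2\in\Z^2$ with these second coordinates and with determinant $1$. The $p$-adic vectors in (P2) are $T^{m_p}u_1,T^{m_p}u_2$ for some $m_p\in\Z_p$. Choose an integer $m'$ which is $p$-adically close to $m_p$ for every $p$ dividing $\prod a_j$. Then $Z(\varphi,0)$ satisfies the assumptions of Proposition \ref{p.good} for the basis $T^{m'}u_1,T^{m'}u_2$.
\end{proof}

At large primes, admissibility can only fail in codimension two. Consider the following pairs of affine forms, each of which has independent linear parts:
\begin{equation}\label{e.pairs}
\begin{gathered}
(\ell_r,\ell_{r'}),\quad(a_j,a_{j'}),\quad(y_j,y_j'),\quad(b_1,b_2),\quad(N_*,b_i),\quad(b,2b_2-1),\\
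(a_j,b),\quad(a_j-b,2b_1+1),\quad(a_j-b,2b_2-1).
\end{gathered}
\end{equation}
Here $r\neq r'$ and $j\neq j'$, and $j$ is ordinary in the second line.

\begin{lemma}\label{l.large}
If $p$ is large enough in terms of the family, and no pair in \eqref{e.pairs} vanishes modulo $p$ at $(\varphi,t)$, then $(\varphi,t)$ is $p$-admissible.
\end{lemma}

\begin{proof}
Condition (P3) is immediate. Condition (P1) holds because the $h_r$ are units and at most one $\ell_r$ is not.

For (P2), only a torus with $p\mid a_j$ matters, and there is at most one. Since $y_j$ or $y_j'$ is a unit, its lattice is $\Z_p(\theta,1)+a_j\Z_p^2$ for some $\theta$. The second coordinate of $z_j$ is a unit: for special $j$, this is because $L_jb_j\equiv-k_j$. Replacing $u_1,u_2$ by their images under a suitable $T^m$ makes $z_j$ proportional to $(\theta,1)$.
\end{proof}

Next we check that there is no obstruction at small primes.

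\begin{lemma}\label{l.small}
Let $N=(N_p)\in\Zh$ have nonzero components. Let $(k_1,k_2)$ be $(1,2)$ or $(2,2)$, or let it be $(1,1)$ with $N$ even. Suppose that infinitely many primes divide $N-k_1-k_2-s$. Then there is a family of type $(k_1,k_2)$ such that, for every $p$, the set of $p$-admissible points has an interior point of area $N_p$.
\end{lemma}

\begin{proof}
\emph{Slit lengths.} We say that we are in the \emph{exceptional case} either in case (c), or when both special tori have type II and $(k_1,k_2)=(1,1)$. In the exceptional case we take $L_2=2$. A torus of type I has $L=1$. For the remaining special slit lengths we take distinct primes $\geq7$ dividing $N-k_1-k_2-s$. This is possible for type III, because any integer $L+1\geq7$ is a sum of two coprime integers $\geq2$.

\emph{Areas.} For each $p$ we choose $b_1,b_2$ and the ordinary $a_j$ in $\Z_p$, in such a way that all areas $a_j$ are nonzero. Then \eqref{e.N} determines $N_*$, and hence $c$.
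\begin{itemize}
\item Let $p$ be odd. If $p\nmid L_1L_2$, take $b_1\equiv b_2\equiv1\pmod p$. If $p=L_i$, take $b_i\equiv1\pmod p$ and $b_{i'}\equiv p\pmod{p^2}$, where $\{i,i'\}=\{1,2\}$. In both cases take $a_j\equiv2b\pmod p$, so that $b$, $a_j$ and $a_j-b$ are units. If $p=L_i$, then $N_*\equiv N-k_1-k_2-s\equiv0\pmod p$.
\item Let $p=2$, outside the exceptional case. Take $b_1$, $b_2$ and the ordinary $a_j$ odd.
\item Let $p=2$, in the exceptional case. Take $b_1\equiv2\pmod4$ and $b_2$ odd. In case (a), take the ordinary $a_j$ odd, so that $N_*\equiv N\equiv0\pmod2$. In case (c), we have $s\geq1$, and we choose the parities of the ordinary $a_j$ so that $N_*$ is even.
\end{itemize}
Condition (P3) holds for each of these choices. For $p=2$, note also that at most one torus of type II or III has even area, and that such a torus is special. Indeed, ordinary tori of type II have odd area. If both special tori have type II, then either $a_2\equiv1+k_2$ is odd, or we are in the exceptional case and both areas are odd.

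\emph{Lattices.} Choose $u_1,u_2\in\Z_p^2$ with second coordinates $b_1,b_2$ and determinant $1$, and put $\Lambda_{j,p}=\Z_pz_j+a_j\Z_p^2$. We want the first coordinates of $\Lambda_{j,p}$ to fill $\Z_p$, except possibly for tori of type I when $p=2$.

This is automatic if $a_j$ is a unit. For a special torus $i$ it suffices that $x_i$ be a unit. If we replace $u_1,u_2$ by $T^mu_1,T^mu_2$, that requirement excludes at most one residue of $m$ modulo $p$. So at most two residues are excluded for odd $p$, and at most one for $p=2$. Hence a suitable $m$ exists.

If the first coordinates of $\Lambda_{j,2}$ form $e_j\Z_2$, with $e_j\geq2$ a power of $2$, we use the form \eqref{e.V2} for torus $j$. Otherwise we use \eqref{e.V1}. This completes the choice of the family.

For \eqref{e.V2}, we realize $\Lambda_{j,p}$ by taking $y_j=a_j/e_j$ and $y_j'$ with $(e_j,y_j')\in\Lambda_{j,p}$. For \eqref{e.V1}, write $\Lambda_{j,p}=\Z_p(1,\theta)+\Z_p(0,a_j)$, put $\alpha=\lambda_1+\lambda_2$ and $\beta=\lambda_2+\lambda_3$, and choose integers with $\alpha\mu+\beta\mu'=1$. Then $y_j=-\beta\theta+\mu a_j$ and $y_j'=\alpha\theta+\mu'a_j$ give the required lattice and the required value of $a_j$. Finally, choose heights with sum $c$.

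We have found $\varphi$ of area $N_p$ satisfying (P2) and (P3). These conditions are open at $\varphi$, since the $a_j$ are nonzero. As $N_p\neq0$, we can perturb $\varphi$, keeping its area, so that all $\ell_r$ are nonzero. Then (P1) holds with $m=0$ in a neighbourhood of $(\varphi,0)$.
\end{proof}

\subsection{Sieving}

Given a family and a large integer $P_0$, consider a set $E=\prod_pE_p\subset\Zh^d$ of the following form. For $p\leq P_0$, the set $E_p$ is a ball of $p$-admissible points, contained in one residue class modulo $p$. For $p>P_0$, it is the set where no pair in \eqref{e.pairs} vanishes modulo $p$. Each such $E$ has positive Haar measure, and there are countably many of them.

For $P\geq P_0$, let $\cA_P(E)$ be the set of origamis $Z(y)$ such that $y\in\cC\cap\Z^d$ and $y\in E_p$ for all $p\leq P$.

\begin{proposition}\label{p.sieve}
These sets have the following properties.
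\begin{itemize}
\item[(i)] At most $Cn^d/P+o(n^d)$ origamis in $\cA_P(E)$ with at most $n$ squares are not good, where $C$ does not depend on $P$.
\item[(ii)] The pairs $(x,\eta)$ with $\eta\in E$ all have the same class. Their images in absolute homology are linearly independent modulo every prime.
\item[(iii)] Fix one of the two classes, and let $W\subset\Zh$ have positive Haar measure. Then, for some $E$ of that class, the set $\{\eta\in E:\langle x,\eta\rangle\in W\}$ has positive Haar measure.
\end{itemize}
\end{proposition}

\begin{proof}
(i) This is the elementary case of the sieve in \cite{PS}. By Lemmas \ref{l.localglobal} and \ref{l.large}, at a point which is not good, either $\min(a_1,a_2)\leq2$, or some pair in \eqref{e.pairs} vanishes modulo a prime $p>P$. Both properties are unchanged by Dehn twists in vertical cylinders. So we may reduce the twists modulo the $\ell_r$, and count in a box of side $O(n)$.

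There are $O(n^{d-1})$ points where $\min(a_1,a_2)\leq 2$ or where one of the forms is zero. At the other points $p=O(n)$, and each such prime accounts for $O(n^d/p^2)$ points. Summing over $p>P$ gives (i).

(ii) The class is constant because $E_2$ lies in one residue class. The same count shows that the points to which Lemma \ref{l.localglobal} applies are dense in $E$. They give primitive origamis, and independence modulo $p$ depends only on $\eta$ modulo $p$.

(iii) The area is a linear form in which the height of an annulus has coefficient $1$. So it pushes the Haar measure restricted to $E_p$ to a measure with a density $0\leq g_p\leq1$ on $\Z_p$. For $p>P_0$ we have $g_p\geq1-O(1/p)>0$ and $\int(1-g_p)=O(1/p^2)$. Hence $\sum_p(1-g_p(N_p))$ converges for almost every $N$. The image of the Haar measure restricted to $E$ has density $\prod_pg_p(N_p)$. This density is therefore positive at almost every $N$ such that $g_p(N_p)>0$ for all $p\leq P_0$.

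By the Borel--Cantelli lemma, almost every $N$ satisfies the assumptions of Lemma \ref{l.small}. Use type $(1,2)$ for the non-alternating class. For the alternating class, use $(2,2)$ if $N$ is odd and $(1,1)$ if $N$ is even. By Lemma \ref{l.small} and \eqref{e.class}, almost every $N$ has an $E$ of the prescribed class with $g_p(N_p)>0$ for all $p\leq P_0$. As there are countably many $E$, this proves (iii).
\end{proof}

\section{Almost all primitive origamis are good}\label{s.density}

\subsection{The monodromy of $\cH$ on profinite periods}

Let $R$ be the radical of the intersection form on $V$, so that $H=V/R$ is the absolute homology. Let $G$ be the monodromy group of the local system $V$ over $\cH$. It preserves $q$ and the intersection form. Write $\widehat G$ for its closure acting on $\Vh=V\otimes\Zh$. Call $(\xi,\eta)\in\Vh^2$ \emph{primitive} if its image in $H/pH$ is linearly independent for every $p$. An origami is primitive exactly when its pair of periods is.

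\begin{lemma}\label{l.orbits}
Two primitive pairs lie in the same $\widehat G$-orbit if and only if they have the same values of $\langle\xi,\eta\rangle\in\Zh$, $q(\xi)$ and $q(\eta)$.
\end{lemma}

\begin{proof}
We use the following theorem of Janssen \cite[\S\S2--3]{Ja}, see also \cite{Eb}. Let $\Delta$ be a generating subset of $V$ on which $q=1$. Suppose that $\Delta$ is a single orbit of the group $G_\Delta$ generated by the transvections $\xi\mapsto\xi+\langle\xi,\delta\rangle\delta$, $\delta\in\Delta$. Suppose also that six elements of $\Delta$ have intersection diagram $E_6$. Then $G_\Delta$ is the group of all isometries of $V$ which preserve $q$ and fix $R$ pointwise.\footnote{The resulting description of $G$ is known in absolute homology \cite{Gu}, and on $V$ for $g\geq5$ \cite{CS}.}

Take a chain in $\cH$ in which each torus is a single horizontal cylinder. Form the graph whose vertices are the horizontal cylinders and whose edges are the horizontal saddle connections. Its simple cycles are the cycle through the ports, some loops, and possibly a cycle of length two in the block II$^*$. The group $V$ is generated by the horizontal cores together with one curve following each of these cycles. Each such curve becomes the core of a cylinder after the horizontal cylinders are suitably twisted.

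All these classes have $q=1$, and their transvections lie in $G$. They are connected to one another by intersection numbers $\pm1$, so they lie in one orbit $\Delta$ of the group that their transvections generate.

Let $\omega$ be the core of an annulus, and let $\delta$ be the curve through the ports. For two tori crossed by $\delta$, let $\alpha_j$ be the horizontal core, and let $\beta_j$ be the curve crossing the complement of the slit in its horizontal circle. After twisting $\beta_j$ about $\alpha_j$, we have $\langle\beta_j,\delta\rangle=0$. Then the path $\beta_1,\alpha_1,\delta,\alpha_2,\beta_2$, with $\omega$ attached to $\delta$, is an $E_6$ diagram. So Janssen's theorem applies. By strong approximation, $\widehat G$ contains all isometries of $\Vh$ which preserve $q$ and fix $R$.

Now take two primitive pairs with the same invariants, and work at one prime $p$. By Witt's theorem, their images in $H/pH$ differ by a symplectic map. If $p=2$ and $q|_R=0$, we can choose this map to preserve $q$. If $q|_R\neq0$, every symplectic map of $H$ has a lift to $V$ preserving $q$.

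If the images agree modulo $p^r$, with $r\geq1$, then a symplectic map congruent to the identity modulo $p^r$ makes them agree modulo $p^{r+1}$. Indeed, this amounts to finding a symmetric bilinear form on $H/pH$ with prescribed values against $\xi$ and $\eta$. The only compatibility condition is the equality of the two pairings.

So we may assume that the pairs agree in $H\otimes\Z_p$. They then differ by two elements of $R\otimes\Z_p$, on which $q$ vanishes if $p=2$. By primitivity, a shear in $\mathrm{Hom}(H,R)\otimes\Z_p$ preserving $q$ removes this difference.
\end{proof}

\subsection{Limit densities}

We discard the closed null set of surfaces with nontrivial translation automorphisms. Let $\cX$ be the flat bundle with fibre $\Vh^2$ over the surfaces in $\cH$ of area at most $1$. Let $\nu$ be the finite measure on $\cX$ which is locally Lebesgue measure in period coordinates times Haar probability measure. The group $SL(2,\Z)$ acts on the base and on the fibres, and it preserves $\nu$. The primitive pairs form a closed subset $\cX_{prim}$, and
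\begin{equation}\label{e.prim}
\frac{\nu(\cX_{prim})}{\nu(\cX)}=\prod_p(1-p^{-2g})(1-p^{1-2g})=\frac1{\zeta(2g-1)\zeta(2g)}.
\end{equation}

An origami $\cO$ with periods $(x,y)$ and at most $n$ squares defines the point $(\cO/\sqrt n,x,y)$ of $\cX$. Let $\nu_n$ be $n^{-d}$ times the counting measure on these points. Counting lattice points in period charts shows that $\nu_n\to\nu$ locally. No mass escapes, because the total number of origamis is asymptotic to the Masur--Veech volume times $n^d$ (see \cite{EO}).

We work along a subsequence of values of $n$ such that, for each of the countably many sets of origamis $\cA$ considered below, $\nu_n|_{\cA}$ converges. The limit is $f_{\cA}\,\nu$ for some function $0\leq f_{\cA}\leq1$.

\begin{lemma}\label{l.ergodic}
If $\cB$ is $SL(2,\Z)$-invariant, then almost everywhere on $\cX_{prim}$ the function $f_{\cB}$ depends only on the area of the base point, on $\langle\xi,\eta\rangle\in\Zh$, and on the class of $(\xi,\eta)$.
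\end{lemma}

\begin{proof}
The function $f_{\cB}$ is $SL(2,\Z)$-invariant. Let $f_M$ be its conditional expectation on the finite cover of the base with fibre $(V/MV)^2$. The principal congruence subgroup of level $M$ preserves $f_M$, and it acts on this cover through the linear action of $SL(2,\R)$.

The group $SL(2,\R)$ is ergodic on each area level of each component of the cover: the argument of Masur \cite{Ma} and Veech \cite{Ve} applies to connected finite covers. By Moore's theorem, its lattices are ergodic as well. So $f_M$ depends only on the area and on the $G$-orbit of $(\xi,\eta)$ modulo $M$.

Letting $M$ run through the factorials, we see that $f_{\cB}$ depends only on the area and on the $\widehat G$-orbit. We conclude by Lemma \ref{l.orbits} and the action of $SL(2,\Z)$ on the values of $q$ described in \S\ref{ss.good}.
\end{proof}

\begin{lemma}\label{l.indep}
Let $\cA=\cA_P(E)$, and let $\cB$ be $T$-invariant. Then
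\[\lim\nu_n(\cA\cap\cB)=\int f_{\cA}f_{\cB}\,d\nu.\]
\end{lemma}

\begin{proof}
The set $\cA$ is defined by a vertical cylinder diagram with fixed widths, by the cone $\cC$, and by a congruence condition on $y$ modulo some $M$. Define $\cA^\delta$ in the same way, but allow each vertical saddle connection to have length within a factor $1+\delta$ of its length at some point of $\cC$. Counting the parameters $y$ modulo Dehn twists shows that $\int(f_{\cA^\delta}-f_{\cA})\,d\nu\to0$ as $\delta\to0$.

Consider two origamis in a sufficiently small period chart (after rescaling), with the same $x$ and with the same $y$ modulo $M$. They have a common triangulation. The resulting piecewise affine map preserves vertical lines and widths, and it changes vertical lengths by a factor of at most $1+\delta$. So if one of them lies in $\cA$, the other lies in $\cA^\delta$.

Let $m\neq0$. The real periods of $T^{-m}\cO$ are $x'=x-my$. Consider a box in $\cX$ obtained by restricting $x$ and $x'$ to small cubes, and by fixing their residues modulo $mM'$, where $M\mid M'$. In the coordinates $(x,x')$, the origamis in this box form a product set $Y\times Y'$, and $y$ is constant modulo $M$ on it.

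Let $Y_0\subset Y$ be the projection of $\cA$, and let $Y_0'\subset Y'$ be the projection of $T^m\cA$. Inside the box,
\[\cA\cap T^m\cA\subset Y_0\times Y_0',\qquad Y_0\times Y'\subset\cA^\delta,\qquad Y\times Y_0'\subset T^m\cA^\delta.\]
So the proportion of $\cA\cap T^m\cA$ in the box is at most the product of the proportions of $\cA^\delta$ and $T^m\cA^\delta$. We let $n\to\infty$, then shrink the boxes using the martingale convergence theorem, and finally let $\delta\to0$. This gives
\begin{equation}\label{e.corr}
f_{\cA\cap T^m\cA}\leq f_{\cA}\,f_{T^m\cA}\quad\text{almost everywhere.}
\end{equation}

Put $\Phi_K=\frac1K\sum_{m=1}^K\mathbf 1_{T^m\cA}$ and $\phi_K=\frac1K\sum_{m=1}^Kf_{T^m\cA}$. For a bounded continuous function $\phi$ on $\cX$, expanding the square and using \eqref{e.corr} yields
\[\lim\int(\Phi_K-\phi)^2\,d\nu_n\leq\int(\phi_K-\phi)^2\,d\nu+\frac{\nu(\cX)}K.\]
Let $\phi$ tend to $\phi_K$ in $L^2(\nu)$. By the Cauchy--Schwarz inequality,
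\[\Big|\lim\int_{\cB}\Phi_K\,d\nu_n-\int f_{\cB}\,\phi_K\,d\nu\Big|\leq\frac{\nu(\cX)}{\sqrt K}.\]
By $T$-invariance, the two integrals are $\nu_n(\cA\cap\cB)$ and $\int f_{\cA}f_{\cB}\,d\nu$. Now let $K\to\infty$.
\end{proof}

\subsection{The density of good origamis}

\begin{theorem}\label{t.good}
The number of good origamis in $\cH$ with at most $n$ squares, and the number of primitive ones, are both asymptotic to $\nu(\cX_{prim})\,n^d$.
\end{theorem}

\begin{proof}
Let $\cB$ be the set of origamis that are not good. Any sequence of values of $n$ has a subsequence of the kind considered above. Along it, Lemma \ref{l.ergodic} allows us to write $f_{\cB}=F(a,N,\chi)$ on $\cX_{prim}$, where $a\in(0,1]$ is the area, $N\in\Zh$ is the pairing and $\chi$ is the class. We claim that $F=0$ almost everywhere.

Fix $E$, of class $\chi$. By Lemma \ref{l.indep} and Proposition \ref{p.sieve}(i),
\begin{equation}\label{e.small}
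\int f_{\cA_P(E)}\,f_{\cB}\,d\nu\leq C/P.
\end{equation}
Let $\Omega\subset\cC$ be the set where the area is at most $1$ and each twist parameter lies in $[0,\ell_r)$. The map $y\mapsto Z(y)$ is boundedly finite-to-one on the integer points of $n\Omega$, and these points equidistribute in $\Omega\times\Zh^d$.

Consider the projection of $\cX$ to $(0,1]\times(\Vh^2/\widehat G)$. It follows that the image of $f_{\cA_P(E)}\nu$ is at least a constant, independent of $P$, times the image of Lebesgue times Haar measure on $\Omega\times E$. Using Proposition \ref{p.sieve}(ii) and letting $P\to\infty$ in \eqref{e.small}, we obtain
\[\int_\Omega\int_EF\big(\langle x,y\rangle,\langle x,\eta\rangle,\chi\big)\,d\eta\,dy=0.\]
The area pushes Lebesgue measure on $\Omega$ to a multiple of $a^{d-1}da$. Since this holds for all $E$, Proposition \ref{p.sieve}(iii) shows that $F$ vanishes almost everywhere for Lebesgue times Haar measure, for both classes. The distribution of $(a,N)$ on $\cX_{prim}$ is absolutely continuous with respect to this measure, so the claim follows.

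Hence the $\nu_n$-mass of the good origamis tends to $\int(1-f_{\cB})\,d\nu\geq\nu(\cX_{prim})$. On the other hand, good origamis are primitive, and $\limsup\nu_n(\cX_{prim})\leq\nu(\cX_{prim})$ because $\cX_{prim}$ is closed.
\end{proof}

\section{Arithmeticity of the Kontsevich--Zorich monodromy}\label{s.arith}

\subsection{Zariski density}

By Eskin--Filip--Wright \cite[Theorems 1.1--1.3]{EFW}, there is a finite union of proper affine invariant submanifolds of $\cH$ outside which every origami has $\Gamma(\cO)$ Zariski dense in $Sp(H_1^{(0)}(\cO,\R))$. This union is closed and has measure zero. Since $\nu_n\to\nu$, it contains $o(n^d)$ origamis with at most $n$ squares.

\subsection{Arithmeticity}

In view of Theorem \ref{t.good}, Theorem \ref{t.main} now follows from the next statement.

\begin{theorem}\label{t.criterion}
If $\cO$ is a good origami of genus $g\geq3$ and $\Gamma(\cO)$ is Zariski dense, then $\Gamma(\cO)$ has finite index in $Sp(H_1^{(0)}(\cO,\Z))$.
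\end{theorem}

\begin{proof}
We use the criterion of Singh and Venkataramana \cite[Theorem 1.2]{SV}. It states that a Zariski dense subgroup of an integral symplectic group has finite index if it contains three transvections with two properties. First, their directions span a non-isotropic three-dimensional space $W$. Second, their restrictions to $W$ generate a group containing a nontrivial element of the unipotent radical of $Sp(W)$. We verify these properties by the method used in \cite{SV} for hypergeometric groups.

Let $N$ be the number of squares. Let $\gamma_i$ be the core of $C_i$, and let $\delta_i$ be the core of the other strip in the direction $u_i$, which has area $N-k_i$. The class $\sigma_i=k_i\gamma_i+\delta_i$ is the sum of all strips in this direction. It lies in the tautological plane and has holonomy $Nu_i$, and $\langle\sigma_1,\sigma_2\rangle=\pm N$. So $\gamma_i^0=\gamma_i-\sigma_i/N$ is the projection of $\gamma_i$ to $H_1^{(0)}(\cO,\Q)$. As $\gamma_1$ and $\gamma_2$ are disjoint,
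\[\langle\gamma_1^0,\gamma_2^0\rangle=\mp1/N.\]

There is an affine multitwist which twists $k_i(N-k_i)$ times about $\gamma_i$ and once about $\delta_i$. For $\xi\in H_1^{(0)}$ we have $\langle\delta_i,\xi\rangle=-k_i\langle\gamma_i,\xi\rangle$. So this multitwist acts by
\[\xi\mapsto\xi+k_i\langle\gamma_i,\xi\rangle\big((N-k_i)\gamma_i-\delta_i\big)=\xi+Nk_i\langle\gamma_i^0,\xi\rangle\gamma_i^0.\]
These two transvections fix the orthogonal complement of the plane $\Pi=\Q\gamma_1^0\oplus\Q\gamma_2^0$. On $\Pi$ they have matrices
\[\begin{pmatrix}1&\mp k_1\\0&1\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}1&0\\ \pm k_2&1\end{pmatrix}.\]
Since $k_1,k_2\leq2$, these generate a subgroup of finite index in $SL(2,\Z)$. Therefore $\Gamma(\cO)$ contains a nontrivial transvection along every line of $\Pi$.

By Zariski density, $\Gamma(\cO)$ also contains a transvection along a vector $e+f$, with $0\neq e\in\Pi$ and $0\neq f\in\Pi^\perp$. Choose $e'\in\Pi$ with $\langle e,e'\rangle\neq0$. The vectors $e$, $e'$, $e+f$ span $W=\Pi\oplus\Q f$, whose radical is $\Q f$. The transvections along $e$ and $e+f$ induce transvections of $W/\Q f$ along the same line. So a suitable product of their powers acts on $W$ by $\xi\mapsto\xi+r\langle e,\xi\rangle f$ with $r\neq0$. This is a nontrivial element of the unipotent radical.
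\end{proof}

\begin{proof}[Proof of Corollary \ref{c.main}]
The principal stratum is connected and non-hyperelliptic, and it has larger dimension than every other stratum of genus $g$. So it contains almost all origamis of genus $g$, and (i) follows from Theorems \ref{t.main} and \ref{t.good} together with \eqref{e.prim}.

In $\cH(2g-2)$, all periods are absolute. An origami whose period lattice has index $m$ in $\Z^2$ is therefore the image of a primitive origami under an integral matrix of determinant $m$. The two have the same affine group and the same monodromy. Let $B(n)=o(n^{2g})$ be the number of primitive exceptions with at most $n$ squares. There are at most $m^2$ sublattices of index $m$, so the total number of exceptions is at most $\sum_mm^2B(n/m)$. This is $o(n^{2g})$ by dominated convergence, which proves (ii).
\end{proof}

\subsection{Final comments}\label{ss.final}

The argument of Section \ref{s.density} says nothing about an individual orbit. In particular, it does not exclude infinitely many thin Teichm\"uller curves whose origamis have density zero. By Theorem \ref{t.criterion}, the question in \cite{KM} would be answered for primitive origamis in $\cH$ if one could show that all of them are good outside finitely many proper orbit closures.

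Hyperelliptic components need a different arithmeticity criterion. For an origami in $\cH^{hyp}(2g-2)$, the $2g+1$ regular Weierstrass points project to $2$-torsion points of the square torus, and their distribution depends only on the periods modulo $2$. When $g\geq4$, a positive proportion of origamis have at least three of them over each nonzero $2$-torsion point. In any rational direction, at least six Weierstrass points then lie in the interior of cylinders, and each cylinder contains only two. Such origamis have no two-cylinder direction, so they are never good. We do not know whether their monodromies are typically arithmetic or thin.

\end{document}
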